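# The circle and divisor problems via decoupling along a unipotent flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error terms in the Gauss circle problem and the Dirichlet divisor problem are $O(x^{41/132+\varepsilon})$, where $41/132=0.310606\ldots$. We also obtain asymptotic formulae for sums of $d(n)$ and $r(n)$ over every interval $(x,x+x^{3/10+\varepsilon}]$. The main tool is a weighted twelfth moment inequality for orbit integrals of a unipotent flow on the space of affine lattices.

## 1. Introduction

De Faveri and Pandey [FP], and Miao and Zhang [MZ] in the depth aspect, bound moments of $L$-functions by showing that exponential sums with square-root phases and divisor-type coefficients are rarely large. The announced proof of the Riemann hypothesis for Dirichlet $L$-functions (see [Ba]) gives the optimal exponents for those moments. It is not known to give optimal bounds for the individual square-root sums, and it is not used here.

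We bound the individual sums in the unperturbed archimedean case. Put $e(y)=e^{2\pi iy}$ and
$$S(T,N)=\sum_{a,b\ge1}w\big(\sqrt{ab/N}\big)\,e\big(T\sqrt{ab/N}+\alpha a\big),$$
where $\alpha\in\frac14\mathbb Z$, and $w$ is smooth, supported in $[1/2,2]$, with $w^{(j)}\ll_j1$. These sums control
$$\Delta(x)=\sum_{n\le x}d(n)-x(\log x+2\gamma_{\rm E}-1),\qquad P(x)=\sum_{n\le x}r(n)-\pi x,$$
where $\gamma_{\rm E}$ is Euler's constant and $r(n)$ counts representations as a sum of two squares.

**Previous results.** The bound $\Delta(x),P(x)\ll x^{\theta+\varepsilon}$ is conjectured for $\theta=1/4$. The main steps since the Bombieri–Iwaniec method [BI] are:

| Source | $\theta$ |
|---|---|
| Iwaniec–Mozzochi [IM] | $7/22=0.31818\ldots$ |
| Huxley [Hu] | $131/416=0.31490\ldots$ |
| Li–Yang [LY] | $0.31448\ldots$ |
| 2026 preprints (see [NB] and [SC, §1.2]) | $209/670=0.31194\ldots$ |

The preprint [SC] goes on to treat both problems by small cap decoupling. I have not been able to check its final exponent, and I claim no comparison with it.

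For short intervals, Ivić and Zhai [IZ] proved $\Delta(x+U)-\Delta(x)\ll x^{1/4+\varepsilon}U^{1/4}$. As far as I know, asymptotic formulae in all intervals of length $U$ were available only for $U>x^{\theta+\varepsilon}$, with $\theta$ a pointwise exponent.

**New results.**

**Theorem 1.** $\Delta(x),\,P(x)\ll_\varepsilon x^{41/132+\varepsilon}$.

**Theorem 2.** For $\mathcal E\in\{\Delta,P\}$ and $1\le U\le x$,
$$\mathcal E(x+U)-\mathcal E(x)\ll_\varepsilon x^{1/4+\varepsilon}U^{1/6}.$$
In particular, for $x^{3/10+\varepsilon}\le U\le x$,
$$\sum_{x<n\le x+U}d(n)\sim U\log x,\qquad \sum_{x<n\le x+U}r(n)\sim\pi U.$$

**Theorem 3.** Let $N,T\ge1$, and let $c_0>0$ be a small absolute constant.

(i) If $N\ll T^{4/7}$, then $S(T,N)\ll_\varepsilon T^{1/6+\varepsilon}N^{7/12}$.

(ii) If $N^{7/3}\ll T\le c_0N^{5/2}$, then $S(T,N)\ll_\varepsilon T^{1/60+\varepsilon}N^{14/15}$.

**Method.** Part (i) is the main point. We write $S(T,N)$ as an integral along a curve in the space of affine lattices. Locally this curve follows the unipotent flow studied by Elkies and McMullen [EM]. Perturbing the initial point changes the phase along an orbit by an arbitrary cubic polynomial. Since Haar measure is invariant, decoupling for the twisted cubic can be applied afresh at every scale. This gives square-root cancellation in a weighted $L^{12}$ sense. We then thicken our particular curve and show that the resulting tube hardly overlaps itself.

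The weight is inspired by refined decoupling [GIOW], and the narrow frequency window in (A3) below by [PS]. The thickening is related to [FF], and Lemma 6(b) is an easy case of the second spacing problem of [BI]. Part (ii) is a two-variable version of Heath-Brown's argument [HB]. A shift followed by a Taylor expansion is also used in [SC].

**Notation.** Fix a small $\varepsilon>0$ and let $T$ be large. We write $A\prec B$ if $A\ll_\varepsilon T^{C\varepsilon}B$ with $C$ absolute. In summation ranges, $b\sim B$ means $B\le b<2B$. Put
$$L=\lceil T^\varepsilon\rceil,\qquad D=L^3.$$

**Quoted results.** Besides classical tools, we use the following.

* **Decoupling** ([BDG]; see [GLYZ] for this form). Partition $[0,1]$ into intervals $I$ of length $1/L$. If $f_I$ has Fourier support within $O(L^{-3})$ of $\{(\tau,\tau^2,\tau^3):\tau\in I\}$, then $\|\sum f_I\|_{12}^{12}\ll_\varepsilon L^\varepsilon(\sum\|f_I\|_{12}^2)^6$.
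* **Vinogradov's mean value theorem** [BDG]. We have $\int_{[0,1]^5}|\sum_{j\le J}e(\beta_1j+\dots+\beta_5j^5)|^{30}d\beta\ll J^{15+\varepsilon}$.
* **Derivative test** [HB, Theorem 1]. If $k\ge3$, $K=k(k-1)$, and $|f^{(k)}|\asymp\lambda$ on an interval of length at most $A$, then the sum of $e(f(n))$ over that interval is $\ll A^{1+\varepsilon}(\lambda^{1/K}+A^{-1/K}+A^{-2/K}\lambda^{-2/(kK)})$.
* **Bourgain's exponent pair** $(13/84+\varepsilon,\,55/84+\varepsilon)$ [Bo].
* **Spacing** [FI, Lemma 1]. For fixed $c,c'\ne0$, the number of $m,m'\sim M$ and $k,k'\sim K$ with $|(m/m')^c-(k/k')^{c'}|<\delta$ is $\ll MK\log(2MK)+\delta M^2K^2$.
* **Siegel's formula.** The mean of $\sum_{0\ne p\in\Lambda}\psi(p)$ over planar lattices $\Lambda$ of covolume $V$ is $V^{-1}\int\psi$.

## 2. A twelfth moment inequality

Let $G$ be the group of maps $g=(\gamma,q):p\mapsto\gamma p+q$, with $\gamma\in SL_2(\mathbb R)$ and $q\in\mathbb R^2$. Its Haar measure is $dg=d\gamma\,dq$, where $SL_2(\mathbb R)/SL_2(\mathbb Z)$ has volume one. Let $\Omega$ be the space of translates of lattices of covolume $V$, with its $G$-invariant probability measure $d\omega$.

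Regard $G$ as $3\times3$ matrices acting on $(u,v,1)^{\mathsf T}$. In terms of matrix units, put
$$X=e_{13}+e_{21},\quad E_0=e_{23},\quad E_1=\tfrac13(e_{13}-2e_{21}),\quad E_2=\tfrac23(e_{22}-e_{11}),\quad E_3=2e_{12}.$$
These form a basis of the Lie algebra, with $[X,E_0]=0$ and $[X,E_j]=jE_{j-1}$ for $j\geq 1$. Let $s_t=\exp(tX)$ and $z_y=\exp(yE_0)$, so that $z_y$ is translation by $(0,y)$. Then
$$s_tE_js_{-t}=\sum_{i\le j}\binom ji t^{j-i}E_i.\tag{2.1}$$

Call continuous functions $F:\Omega\to\mathbb C$ and $\Psi:\Omega\to(0,\infty)$ an *admissible pair* if the following hold with constants independent of $T$ and $V$.

* **(A1)** $F\ll\Psi$, and $F(g\omega)-F(\omega)\ll\|g-1\|\Psi(\omega)$ for $g$ in a fixed neighbourhood of $1$.
* **(A2)** $\Psi(g\omega)\ll(1+|q|/D)^3\Psi(\omega)$ whenever $g=(\gamma,q)$ has $\|\gamma\|\le2$.
* **(A3)** There is $\nu_0$ with $1/4\le|\nu_0|\le4$ such that each function $y\mapsto F(z_y\omega)$ is a finite linear combination of exponentials $e(\nu y)$ with $|\nu-\nu_0|\le1/D$.

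For an interval $I$, define
$$F_I(\omega)=\int_IF(s_t\omega)\,dt,\qquad W_I(\omega)=\int_I\Psi(s_t\omega)^2dt,\qquad H_I=|F_I|^{12}W_I^{-5}.$$
The subscript $\ell$ will mean $I=[0,\ell]$.

**Proposition 4.** Let $(F,\Psi)$ be admissible and $D^{10}\le\ell\le T$.

(a) $\displaystyle\int_\Omega H_\ell\prec\ell\int_\Omega\Psi^2$.

(b) For every $\omega$,
$$H_\ell(\omega)\prec W_\ell(\omega)+\ell^6\int_{\mathcal B}H_\ell(g\omega)\,dg.$$
Here $\mathcal B\subset G$ is defined, with suitable absolute constants, by
$$\gamma_{11}-1,\ \gamma_{22}-1\ll D\ell^{-2},\quad\gamma_{12}\ll D\ell^{-3},\quad\gamma_{21}\ll1,\quad q_1-\gamma_{21}\ll D/\ell,\quad q_2\ll D.\tag{2.2}$$

*Proof.* **Linearization.** For $x=(x_0,\dots,x_3)\in\mathbb R^4$, put
$$g_x=z_{x_0}\exp\Big(\sum_{j=1}^3x_j\ell^{-j}E_j\Big),\qquad y(x,t)=\sum_{j=0}^3x_j(t/\ell)^j,\qquad\langle x\rangle=1+|x|/D.$$
Fix $\omega$. For $I\subset[0,\ell]$, let
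$$\widetilde F_I(x)=\int_IF(z_{y(x,t)}s_t\omega)\,dt.$$

Suppose $0\le t\le\ell$ and $|x|\le c\sqrt\ell$, with $c$ small. By (2.1),
$$s_tg_xs_{-t}=z_{x_0}\exp\big((y(x,t)-x_0)E_0+O(|x|/\ell)\big)=k\,z_{y(x,t)},$$
where $k=1+O((1+|x|)^2/\ell)$. Hence (A1) and (A2) give
$$F(s_tg_x\omega)-F(z_{y(x,t)}s_t\omega)\ll(1+|x|)^5\ell^{-1}\Psi(s_t\omega).$$
Using Cauchy–Schwarz, $\ell\ge D^{10}$, and (A2) again, we obtain
$$F_I(g_x\omega)-\widetilde F_I(x)\ll\langle x\rangle^5W_I(\omega)^{1/2},\qquad\langle x\rangle^{-6}\ll\frac{W_I(g_x\omega)}{W_I(\omega)}\ll\langle x\rangle^6.$$

For every $x$ we also have the trivial bound
$$\widetilde F_I(x)\ll\langle x\rangle^3\ell^{1/2}W_I(\omega)^{1/2}.\tag{2.3}$$
This is $\ll\langle x\rangle^5W_I(\omega)^{1/2}$ when $|x|>c\sqrt\ell$. Consequently
$$W_I(\omega)^{-5}|\widetilde F_I(x)|^{12}\ll\langle x\rangle^{60}\big(H_I(g_x\omega)+W_I(\omega)\big)\qquad(x\in\mathbb R^4),\tag{2.4}$$
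$$H_I(g_x\omega)\ll W_I(\omega)^{-5}|\widetilde F_I(x)|^{12}+W_I(\omega)\qquad(|x|\le D).\tag{2.5}$$
These two estimates lose no power of $D$, which is what allows us to iterate them.

**Proof of (a).** Set $x_0=0$, and partition $[0,\ell]$ into $L$ equal intervals $I$. Choose a Schwartz function $\varphi$ on $\mathbb R^3$ with compactly supported Fourier transform and $|\varphi|\ge1$ on the unit ball.

By (A3), the function $f_I(x)=\varphi(x/D)\widetilde F_I(x)$ has Fourier support within $O(L^{-3})$ of $\{\nu_0(\tau,\tau^2,\tau^3):\tau\in I/\ell\}$. Since $\sum_IW_I=W_\ell$, decoupling and Hölder's inequality give
$$\int_{|x|\le D}|\widetilde F_\ell|^{12}\ll_\varepsilon L^\varepsilon\Big(\sum_I\|f_I\|_{12}^2\Big)^6\le L^\varepsilon W_\ell(\omega)^5\sum_IW_I(\omega)^{-5}\|f_I\|_{12}^{12}.$$
By (2.4) and (2.5), it follows that
$$\int_{|x|\le D}H_\ell(g_x\omega)\,dx\ll_\varepsilon L^\varepsilon\int_{\mathbb R^3}|\varphi(x/D)|^{12}\langle x\rangle^{60}\Big(\sum_IH_I(g_x\omega)+W_\ell(\omega)\Big)dx.$$

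Integrate over $\omega$, using the invariance of $d\omega$ under $g_x$ and $s_t$. For $\mathcal K(\ell)=\ell^{-1}\int_\Omega H_\ell$, this gives
$$\mathcal K(\ell)\le C_\varepsilon L^\varepsilon\Big(\mathcal K(\ell/L)+\int\Psi^2\Big).$$
After at most $1/\varepsilon$ iterations we reach a length $\ell'<D^{10}$. There Cauchy–Schwarz gives $H_{\ell'}\ll\ell'^6W_{\ell'}$, so $\mathcal K(\ell')\ll D^{60}\int\Psi^2$. This proves (a).

**Proof of (b).** On $\mathbb R^4$, the function $\widetilde F_\ell$ has Fourier support in a fixed ball. It therefore equals its convolution with a fixed Schwartz function. Evaluate this convolution at $0$, where $\widetilde F_\ell(0)=F_\ell(\omega)$, and apply Hölder's inequality. Using (2.4) for $|x|\le D$, and (2.3) with rapid decay for $|x|>D$, we get
$$H_\ell(\omega)\ll_\varepsilon W_\ell(\omega)+\int_{|x|\le D}H_\ell(g_x\omega)\,dx.$$

For $|r|\le1$ and any $\omega'$, (A1) and (A2) give $W_\ell(s_r\omega')\asymp W_\ell(\omega')$ and
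$$F_\ell(s_r\omega')-F_\ell(\omega')\ll\Psi(\omega')+\Psi(s_\ell\omega')\ll W_\ell(\omega')^{1/2}.$$
Therefore
$$H_\ell(\omega)\prec W_\ell(\omega)+\int_{|r|\le c}\int_{|x|\le D}H_\ell(s_rg_x\omega)\,dx\,dr.$$

We have $s_rg_x=z_{x_0}s_r\exp(\sum_{j\ge1}y_jE_j)$ with $y_j=x_j\ell^{-j}$, and $(x_0,r,y_1,y_2,y_3)$ are local coordinates on $G$ near $1$. Cut the range of $x_0$ into $O(D)$ short intervals and use left invariance. This shows that the image of $dx\,dr$ is $\ll D\ell^6\,dg$.

Finally, the linear part of $\exp(\sum_{j\ge1}y_jE_j)$ is
$$\begin{pmatrix}1+O(D\ell^{-2})&O(D\ell^{-3})\\O(D\ell^{-1})&1+O(D\ell^{-2})\end{pmatrix},$$
and its translation part is $O(D/\ell)$. Since $s_r(u,v)=(u+r,\,v+ru+r^2/2)$, the element $s_rg_x$ satisfies (2.2). ∎

## 3. Proof of Theorem 3(i)

The trivial bound $S\prec N$ suffices for $N\le T^{2/5}$. So assume $T^{2/5}\le N\ll T^{4/7}$, and put
$$\ell=T^{1/6},\qquad R=\ell^3=T^{1/2},\qquad V=2N/R,\qquad t_*=\tfrac16R\log T.$$

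### 3.1. The sum as an orbit integral

Write $\mu=e^{t/R}$, and define
$$p_t(m,n)=\sqrt N\Big(\frac{\mu m-n/\mu}{R},\ \mu m+n/\mu\Big),\qquad\Lambda_t=p_t(\mathbb Z^2),$$
$$\omega_t=p_t\big((\mathbb Z-\alpha)\times\mathbb Z\big)-(0,T).$$
The lattice $\Lambda_t$ has covolume $V$, so $\omega_t\in\Omega$.

The point $(u,v)=p_t(m,n)$ satisfies $\dot u=v/T$ and $\dot v=u$. Hence $\omega_{t+r}=h_r\omega_t$, where $h_r=\exp\big(r(X+E_3/(2T))\big)$. The matrix $k_r=h_rs_{-r}$ satisfies $k_r'=k_r\,s_rE_3s_{-r}/(2T)$. By (2.1) and Gronwall's inequality,
$$h_rs_{-r}=1+O(\ell^4/T)=1+O(\ell^{-2})\qquad(0\le r\le\ell).\tag{3.1}$$

The dual lattice $\Lambda_t^*$ consists of the vectors
$$\xi_t(a,b)=\frac1{2\sqrt N}\big(R(a/\mu-b\mu),\ a/\mu+b\mu\big),\qquad a,b\in\mathbb Z,$$
and $\xi_t(a,b)\cdot p_t(m,n)=am+bn$. For $a,b>0$, put $t_{ab}=\frac R2\log(a/b)$. Then
$$\xi_t(a,b)=\rho\,\big(R\sinh(\tau/R),\ \cosh(\tau/R)\big),\qquad\rho=\sqrt{ab/N},\quad\tau=t_{ab}-t.\tag{3.2}$$

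Fix a smooth $\eta\ge0$ supported in $[-1,1]$ with $\int\eta=1$. Using $(\rho,\tau)$ as coordinates for $\xi$, let
$$f(\xi)=\eta(\tau)\,w(\rho)\,e\big(T(\rho-\xi_2)\big),$$
extended by zero. Since $T(\rho-\xi_2)=-\xi_1^2/(\rho+\xi_2)$, all derivatives of $f$ are bounded independently of $T$. Its support lies in $|\xi_1|\le3$, $1/2\le\xi_2\le3$.

For $\omega=\Lambda+z$, define
$$\Theta f(\omega)=\sum_{\xi\in\Lambda^*}f(\xi)e(-\xi\cdot z)=V\sum_{p\in\omega}\hat f(p).\tag{3.3}$$
The second equality is Poisson summation. By construction,
$$\Theta f(\omega_t)=\sum_{a,b\ge1}\eta(t_{ab}-t)\,w\big(\sqrt{ab/N}\big)\,e\big(T\sqrt{ab/N}+\alpha a\big).$$
Thus
$$S_0=\frac1\ell\int_{|t|\le t_*}\int_0^\ell\Theta f(\omega_{t+r})\,dr\,dt$$
is the sum $S$ with an extra weight depending on $t_{ab}$. This weight has total variation at most $2$, and equals $1$ for $|t_{ab}|\le t_*-\ell-1$.

In $S-S_0$, the smaller of $a,b$ is therefore $\ll N^{1/2}T^{-1/6}$. Apply partial summation and Bourgain's exponent pair to the larger variable, in residue classes modulo $4$. This gives
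$$S-S_0\prec\sum_{b\ll N^{1/2}T^{-1/6}}T^{13/84}(N/b)^{1/2}\ll T^{1/14}N^{3/4}\ll T^{1/6}N^{7/12},\tag{3.4}$$
where the last step uses $N\ll T^{4/7}$.

### 3.2. The majorant

For a function $h$ on $\Omega$, write $\|h\|_*^2=R^{-1}\int_{|t|\le t_*+\ell}|h(\omega_t)|^2dt$. In this range, $T^{-1/6}\ll\mu\ll T^{1/6}$.

**Lemma 5.** There is a function $\Psi$ with
$$\int_\Omega\Psi^2\prec V,\qquad\|\Psi\|_*^2\prec V,$$
such that on $\{\omega_t:|t|\le t_*+\ell\}$ the function $\Theta f$ is a sum of $O(D)$ functions $D^4F$ with $(F,\Psi)$ admissible.

*Proof.* For $\omega=\Lambda+z$, let $\delta(\omega)$ be the length of a shortest nonzero vector of $\Lambda^*$. Then $\delta\ll V^{-1/2}\asymp T^{1/4}N^{-1/2}$. A shortest nonzero vector of $\Lambda$ has length $V\delta$.

If $(a,b)\ne0$ and $ab\le0$, then $|\xi_t(a,b)|\gg T^{1/3}N^{-1/2}$. So a shortest vector of $\Lambda_t^*$ has $ab>0$. By (3.2),
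$$|\xi_t(a,b)|^2\ge\frac{ab}N\big(1+(t-t_{ab})^2\big),$$
and hence it also has $ab\ll R$. It follows that
$$\delta(\omega_t)\ge N^{-1/2},\qquad\|1/\delta\|_*^2\ll\frac1R\sum_{ab\ll R}\frac N{ab}\prec V.\tag{3.5}$$

Split $f$ smoothly into $O(D)$ pieces $f_j$, each with $\xi_2$ confined to an interval of length $1/D$ and with $\|f_j\|_{C^4}\ll D^4$. Each $\Theta f_j$ satisfies (A3). Moreover $\Theta f_j(g\omega)=\Theta f_j^g(\omega)$, where
$$f_j^g(\xi)=f_j(\gamma^{-\mathsf T}\xi)\,e(-\gamma^{-\mathsf T}\xi\cdot q).$$
For $g$ near $1$, we have $\|f_j^g-f_j\|_{C^3}\ll D^4\|g-1\|$. So (A1) holds for $D^{-4}\Theta f_j$ provided that
$$\Theta\phi\ll\|\phi\|_{C^3}\Psi\quad\text{for all }\phi\text{ supported in a fixed annulus}.\tag{3.6}$$

*Case $V<1$.* A fixed annulus contains $O(1/\delta+V)=O(1/\delta)$ points of $\Lambda^*$. So $1/\delta$ satisfies (3.6), and it clearly satisfies (A2).

Multiply both $D^{-4}\Theta f_j$ and $1/\delta$ by $\min(1,T\delta)$. This factor is translation invariant, and changes by a factor $1+O(\|g-1\|)$ under $g$ near $1$. By (3.5), it equals $1$ on our orbit segment. We obtain admissible pairs with $\Psi=\min(1/\delta,T)$.

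By Siegel's formula, the set where $\delta<r$ has measure $O(Vr^2)$. Thus $\int\Psi^2\ll V\log T$. The bound on the orbit is (3.5).

*Case $V\ge1$.* Take
$$\Psi(\omega)=V\sum_{p\in\omega}\psi(p),\qquad\psi(p)=(1+|p|/D)^{-3}.$$
Condition (A2) is immediate, and (3.6) follows from (3.3). Averaging first over translations and then using Siegel's formula gives
$$\int_\Omega\Psi^2=V\int\psi^2+\Big(\int\psi\Big)^2\prec V.$$

Let $n_K(\omega)$ count the points of $\omega$ with $|p|\le K$. We claim that, uniformly for $K\ge1$,
$$\|\mathbf 1_{n_K>0}\|_*^2\prec K^4/V.$$
This is trivial if $K^4\ge V$. Otherwise, suppose $(u,v)=p_t(m,n)$ lies within $K$ of $(0,T)$. Then
$$4Nmn=v^2-Tu^2=T^2+O(TK^2).$$
Since $4m$ and $n$ are integers, the divisor bound leaves $\prec TK^2/N$ pairs $(m,n)$. Each is counted for a set of $t$ of measure $O(K)$, because $\dot u=v/T\gg1$ along its whole trajectory. The claim follows, since $T/(NR)\asymp1/V$.

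The elementary lattice point bound gives
$$n_K\ll\mathbf 1_{n_K>0}+K/(V\delta)+K^2/V.$$
With (3.5), this yields $\|n_K\|_*\prec K^2V^{-1/2}$. Finally, $\Psi\ll V\sum_{j\ge0}2^{-3j}n_{2^jD}$, so $\|\Psi\|_*\prec V^{1/2}$. ∎

### 3.3. The thickened orbit hardly overlaps itself

Let $\mathcal T\subset[-t_*,t_*]$ be an interval of length at most $R$. Let $\mathcal B_0$ be the set of linear parts allowed by (2.2). For a large constant $C$, put
$$\kappa(t)=\#\{(u,v)\in\Lambda_t:|u|\le CD/\ell,\ |v|\le CD\}\ge1.$$

**Lemma 6.**

(a) $\int_{\mathcal T}\kappa(t)\,dt\prec R$.

(b) For every lattice $\Lambda$, we have $\int_{\mathcal T}\#\{\gamma\in\mathcal B_0:\gamma\Lambda_t=\Lambda\}\,dt\prec1$.

*Proof.* (a) Since $\sqrt N\mu^{\pm1}\ge T^{1/30}>CD$, a nonzero point counted by $\kappa(t)$ has $mn<0$. Then $|u|\ge2\sqrt{N|mn|}/R$ for all $t$, which forces $|mn|\ll D^2\ell^4/N$. As $\dot v=u$, the point is counted for a time $O(DR/\sqrt{N|mn|})$. Summing over $(m,n)$ gives $\prec R\ell^2/N\le R$. The origin contributes at most $R$.

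(b) Fix one solution $(t_0,\gamma_0)$, and put $\mu_0=e^{t_0/R}$. We assume $\mu_0\ge1$; the other case is symmetric.

For any solution $(t,\gamma)$, the matrix $\gamma'=\gamma_0^{-1}\gamma$ obeys the bounds in (2.2) with larger constants, and maps $\Lambda_t$ onto $\Lambda_{t_0}$. Hence
$$\gamma'p_t=p_{t_0}\sigma\quad\text{for some }\sigma\in SL_2(\mathbb Z),$$
and $(t,\sigma)$ determines $\gamma$.

Because $R=\ell^3$, the matrix of $\gamma'$ in the coordinates $(Ru,v)$ has entries $O(D)$. The same is then true in the coordinates $v\pm Ru$, where that matrix is
$$\operatorname{diag}(\mu_0,\mu_0^{-1})\,\sigma\,\operatorname{diag}(\mu^{-1},\mu).$$
Since $\mu\asymp\mu_0$, there are $O(D^3)$ choices for $\sigma_{11},\sigma_{12},\sigma_{22}$. Fix one.

Comparing $v$-coordinates in $\gamma'p_t=p_{t_0}\sigma$ gives
$$\mu_0\sigma_{11}+\sigma_{21}/\mu_0=(\gamma'_{22}+\gamma'_{21}/R)\,\mu,\qquad\mu_0\sigma_{12}+\sigma_{22}/\mu_0=(\gamma'_{22}-\gamma'_{21}/R)/\mu.$$
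The second quantity is now fixed and is $\asymp1/\mu_0$. The product of the two is $1+O(D\ell^{-2})$. So $\sigma_{21}$ has $O(1+D\mu_0^2\ell^{-2})=O(D)$ possible values.

Once $\sigma$ is fixed, the quotient of the two equations determines $\mu^2$ up to a factor $1+O(1/R)$. This confines $t$ to an interval of length $O(1)$. ∎

### 3.4. Conclusion

Let $(F,\Psi)$ be one of the pairs from Lemma 5. Let $\overline H(\Lambda)$ be the mean of $H_\ell$ over the translates of $\Lambda$.

For fixed $\gamma\in\mathcal B_0$, the translation $q$ in (2.2) ranges over a box of size $O(D/\ell)\times O(D)$. The matrix $\gamma^{-1}$ maps a centred box of this shape into a bounded dilate of itself. So the box of translations covers each point of $\mathbb R^2/\gamma\Lambda_t$ at most $\kappa(t)$ times. Therefore
$$\int_{\mathcal B}H_\ell(g\omega_t)\,dg\le\kappa(t)\,V\int_{\mathcal B_0}\overline H(\gamma\Lambda_t)\,d\gamma.$$

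Unfolding, Lemma 6(b), and Proposition 4(a) give
$$\int_{\mathcal T}\int_{\mathcal B_0}\overline H(\gamma\Lambda_t)\,d\gamma\,dt\prec\int_\Omega H_\ell\prec\ell V.$$
By (3.1), (A2) and Lemma 5,
$$\int_{\mathcal T}W_\ell(\omega_t)\,dt\prec R\ell V.$$
Proposition 4(b) now yields
$$\int_{\mathcal T}\frac{H_\ell(\omega_t)}{\kappa(t)}\,dt\prec R\ell V+\ell^7V^2\ll\ell^7V^2.$$

Write $|F_\ell|=(H_\ell/\kappa)^{1/12}\kappa^{1/12}W_\ell^{5/12}$. Hölder's inequality and Lemma 6(a) give
$$\int_{\mathcal T}|F_\ell(\omega_t)|\,dt\prec(\ell^7V^2)^{1/12}R^{1/12}(R\ell V)^{5/12}R^{5/12}=\ell\,V^{7/12}R^{11/12}.$$

By (3.1) and (A1),
$$\int_0^\ell F(\omega_{t+r})\,dr=F_\ell(\omega_t)+O\big(W_\ell(\omega_t)^{1/2}\big).$$
Summing over $O(\log T)$ intervals $\mathcal T$ and the $O(D)$ functions $F$, we obtain
$$S_0\prec V^{7/12}R^{11/12}+R(V/\ell)^{1/2}\ll T^{1/6}N^{7/12}+T^{1/6}N^{1/2}.$$
Together with (3.4), this proves Theorem 3(i). ∎

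## 4. Proof of Theorem 3(ii)

Separate the terms with $a\ge b$ from those with $a<b$, and call the larger variable $a$ in each case. After dyadic subdivision and partial summation, it suffices to bound
$$S'=\sum_{b\sim B}\Big|\sum_{a\in I_b}e(\phi(a,b))\Big|,\qquad\phi(a,b)=T\sqrt{ab/N}+\alpha'a.$$
Here $\alpha'\in\{0,\alpha\}$, $A=N/B\gg N^{1/2}$, and each $I_b$ is an interval on which $a\asymp A$.

The derivative test with $k=6$ gives a bound that we need in Section 5:
$$S(T,N)\prec T^{1/30}N^{9/10}\qquad(T\gg N^{5/2}).\tag{4.1}$$

Now assume the hypothesis of (ii). If $A\ge T^{1/4}$, the test with $k=5$ gives $S'\prec NT^{-1/80}$. This is acceptable because $T\gg N^{16/7}$. So assume $A\le T^{1/4}$, and put
$$\ell=T^{1/6},\qquad J=A/\ell,\qquad Q=N^2\ell^{-4}\ll J^4,\qquad\lambda_0=TA^{-5}=\ell J^{-5}.$$

### 4.1. Reduction to a counting problem

Let $\phi_i=\partial_a^i\phi/i!$. Averaging over shifts gives
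$$S'\ll BJ+\frac1J\sum_{a\asymp A,\ b\sim B}\Big|\sum_{j\le J}e(\phi(a+j,b))\Big|.$$
Attach to $(a,b)$ the box of $\beta\in(\mathbb R/\mathbb Z)^5$ with $\|\beta_i-\phi_i(a,b)\|\le J^{-i}$ for $1\le i\le5$. Since $\phi_6\ll J^{-6}$, partial summation shows that, throughout this box, the inner sum is $O(M(\beta))$, where
$$M(\beta)=\max_{J'\le J}\Big|\sum_{j\le J'}e(\beta_1j+\dots+\beta_5j^5)\Big|.$$
Completion of sums and Vinogradov's mean value theorem give $\int M^{30}\prec J^{15}$.

Let $\nu(\beta)$ count the boxes containing $\beta$, and let $\mathcal N$ count ordered pairs of intersecting boxes. Then $\int\nu\ll NJ^{-15}$ and $\int\nu^2\ll\mathcal NJ^{-15}$. By Hölder's inequality,
$$S'\ll\frac N\ell+J^{14}\int M\nu\prec\frac N\ell+N^{14/15}\mathcal N^{1/30}.$$
It remains to prove
$$\mathcal N\prec T^{1/2}.\tag{4.2}$$

### 4.2. The count

Since $c_0$ is small, $|\phi_5|<1/4$. Hence two intersecting boxes satisfy
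$$|\phi_5(a,b)-\phi_5(a',b')|\le2J^{-5},\qquad\|\phi_4(a,b)-\phi_4(a',b')\|\le2J^{-4}.\tag{4.3}$$

For $\lambda\asymp\lambda_0$, let $a_\lambda(b)$ be the positive real solution of $5\phi_5(a,b)=\lambda$. It has the form $C_1\lambda^{-2/9}b^{1/9}$, with $C_1$ depending only on $T$ and $N$. We have $\partial_a\phi_4=5\phi_5=-7\phi_4/(2a)$, so Taylor's formula gives
$$\phi_4(a,b)=\lambda\big(a-\tfrac97a_\lambda(b)\big)+O(J^{-4})\qquad\text{when }a-a_\lambda(b)\ll J.$$
For a pair satisfying (4.3), both $a-a_\lambda(b)$ and $a'-a_\lambda(b')$ are $O(J)$ for all $\lambda$ in an interval of length $J^{-5}$.

Choose a Schwartz function $\psi\ge0$ that is at least $1$ on a large fixed interval about $0$ and has $\operatorname{supp}\hat\psi\subset[-1,1]$. Majorizing the second condition in (4.3) by a Fejér kernel of order $\asymp Q$, we obtain
$$\mathcal N\ll\frac{J^5}Q\sum_{0\le r\le Q}\int_{\lambda\asymp\lambda_0}\bigg|\sum_{b\sim B}\sum_{a\in\mathbb Z}\psi\Big(\frac{a-a_\lambda(b)}J\Big)e\Big(r\lambda\big(a-\tfrac97a_\lambda(b)\big)\Big)\bigg|^2d\lambda.$$

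Apply Poisson summation in $a$. The double sum vanishes unless $|r\lambda-k|\le1/J$ for an integer $k\ge0$. In that case it is $O(J|\Sigma(y)|)$, where
$$\Sigma(y)=\sum_{b\sim B}e\big(y(b/B)^{1/9}\big),\qquad y=\big(k+\tfrac27r\lambda\big)a_\lambda(B)\asymp r\lambda_0A.$$
For $y>0$, the first and second derivative tests give
$$\Sigma(y)\ll y^{1/2}+B/y.\tag{4.4}$$

**Terms with $k=0$.** Here $r\ll y\ll\ell$, because $\lambda_0A\ge1$ and $r\lambda\le1/J$. Use (4.4) for $r\ge1$ and the trivial bound for $r=0$. These terms contribute
$$\ll\frac{\ell J^2}Q(B^2+Q\ell)=\ell^3+A^2\ll T^{1/2}.$$

**Terms with $k\ge1$.** Restrict to $r\sim\varrho\le Q$ and $k\sim K\asymp\varrho\lambda_0$. Then $y\asymp Y:=KA\gg B$. Substitute $\lambda=(k+\vartheta)/r$ with $|\vartheta|\le1/J$. The contribution is
$$\mathcal N_\varrho\ll\frac{J^6}{Q\varrho}\sup_\vartheta\sum_{r\sim\varrho,\ k\sim K}|\Sigma(y)|^2.\tag{4.5}$$

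If $A\ge N^{5/9}$, the bound $|\Sigma|^2\ll Y$ from (4.4) gives
$$\mathcal N_\varrho\ll QTA^{-3}=N^2T^{1/3}A^{-3}\ll T^{1/2}.$$

Suppose instead that $A<N^{5/9}$. Expanding $y$ in $\vartheta/k$, the linear term cancels:
$$y=C_2\,r^{2/9}k^{7/9}\Big(1+\frac\vartheta k\Big)^{-2/9}\Big(1+\frac{2\vartheta}{9k}\Big)=C_2\,r^{2/9}k^{7/9}\big(1+O((JK)^{-2})\big),$$
where $C_2$ is independent of $r,k,\vartheta$.

Let $m_j$ count the pairs $(r,k)$ with $j\le y<j+1$. The spacing lemma gives
$$\sum_jm_j^2\prec\varrho K+\varrho^2K^2\big(Y^{-1}+(JK)^{-2}\big)\ll\varrho^2(\lambda_0+J^{-2}).$$
Here we used $K^2/Y\asymp\varrho J^{-6}\ll J^{-2}$.

The frequencies $(b/B)^{1/9}$ are bounded and $\gg1/B$ apart. So the mean value theorem for exponential sums, Gallagher's lemma, and (4.4) give
$$\sum_{j\asymp Y}\max_{[j,j+1]}|\Sigma|^4\ll Y\sum_{j\asymp Y}\max_{[j,j+1]}|\Sigma|^2\ll Y^2B.$$

Apply Cauchy–Schwarz in (4.5), noting that $J^6Y/Q\ll A^2$. This yields
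$$\mathcal N_\varrho^2\prec A^4B(\lambda_0+J^{-2})=TB/A+ANT^{1/3}\ll T,$$
since $B\ll A$ and $AN\le N^{14/9}\ll T^{2/3}$. Summing over the dyadic ranges proves (4.2), and hence Theorem 3(ii). ∎

## 5. Proofs of Theorems 1 and 2

For $1\le M\le x$, the truncated Voronoi formulae [Iv, Chapters 3 and 13] state that
$$\Delta(x)=\frac{x^{1/4}}{\pi\sqrt2}\sum_{n\le M}\frac{d(n)}{n^{3/4}}\cos\Big(4\pi\sqrt{nx}-\frac\pi4\Big)+O(x^{1/2+\varepsilon}M^{-1/2}),$$
$$P(x)=-\frac{x^{1/4}}\pi\sum_{n\le M}\frac{r(n)}{n^{3/4}}\cos\Big(2\pi\sqrt{nx}+\frac\pi4\Big)+O(x^{1/2+\varepsilon}M^{-1/2}).$$

Average smoothly over $M\asymp x^{2/5}$ and insert a smooth dyadic partition of unity. For $x\le x'\le2x$, this gives
$$\mathcal E(x')=\sum_{\substack{N\ll x^{2/5}\\N\text{ dyadic}}}\mathcal E_N(x')+O(x^{3/10+\varepsilon}).$$
Recall that $r(n)=4\sum_{ab=n}\sin(\pi a/2)$. So in both cases $\mathcal E_N$ is $x^{1/4}N^{-3/4}$ times a bounded linear combination of sums $S(T,N)$ and their conjugates, with $T\asymp\sqrt{xN}$. The derivative $\mathcal E_N'$ has the same form, with an extra factor $\sqrt{N/x}$.

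The condition $N\ll x^{2/5}$ is equivalent to $N\ll T^{4/7}$. Theorem 3(i) therefore gives
$$\mathcal E_N\ll x^{1/3+\varepsilon}N^{-1/12},\qquad\mathcal E_N'\ll\sqrt{N/x}\;x^{1/3+\varepsilon}N^{-1/12}.\tag{5.1}$$

*Proof of Theorem 1.* Let $C$ be a large constant. Up to factors $x^\varepsilon$, we have the following bounds.

| Range | Estimate | Bound for $\mathcal E_N$ | At most |
|---|---|---|---|
| $N\le Cx^{1/4}$ | (4.1) | $x^{4/15}N^{1/6}$ | $x^{37/120}$ |
| $Cx^{1/4}<N\le x^{3/11}$ | Theorem 3(ii) | $x^{31/120}N^{23/120}$ | $x^{41/132}$ |
| $x^{3/11}<N\ll x^{2/5}$ | (5.1) | $x^{1/3}N^{-1/12}$ | $x^{41/132}$ |

Since $3/10<37/120<41/132$, summing over $N$ proves the theorem. ∎

*Proof of Theorem 2.* If $U\le x^{3/10}$, the divisor bound gives
$$\mathcal E(x+U)-\mathcal E(x)\ll Ux^\varepsilon\le x^{1/4+\varepsilon}U^{1/6}.$$
If $U>x^{3/10}$, the truncation error $x^{3/10+\varepsilon}$ is acceptable. By (5.1) and the inequality $\min(1,y)\le y^{1/6}$,
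$$\mathcal E_N(x+U)-\mathcal E_N(x)\ll\min\big(1,U\sqrt{N/x}\big)\,x^{1/3+\varepsilon}N^{-1/12}\le x^{1/4+\varepsilon}U^{1/6}.$$
Summing over $N$ completes the proof. ∎
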